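\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\co}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sW}{\mathscr W}
\newcommand{\sM}{\mathsf M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\an}{\mathrm{an}}
\newcommand{\rig}{\mathrm{rig}}
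\newcommand{\fs}{\mathrm{fs}}
\newcommand{\lalg}{\mathrm{lalg}}
\newcommand{\Dd}{D_{\mathrm{dif}}^+}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spm}{Sp}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\val}{val}

\title{The Fontaine operator and Breuil's locally analytic socle conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Breuil's locally analytic socle conjecture for definite unitary groups of any rank, under the Taylor--Wiles hypotheses. The local Galois representations may be arbitrary potentially crystalline representations of regular weight, trianguline or not. We also allow monodromy when the Weil--Deligne representation is multiplicity free. The main step uses neither patching nor local models: a maximal companion constituent always comes from a filtration of the $(\varphi,\Gamma)$-module with the corresponding weights. We prove this by comparing the Fontaine operator with two-sided ideals of the enveloping algebra.
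\end{abstract}

\tableofcontents

\section{Introduction}

Let $p$ be a prime, $F/F^+$ a CM extension in which every place above $p$ splits, and $\mathbb G$ a definite unitary group in $n$ variables attached to $F/F^+$ (the standing assumptions are in \S~\ref{global}). Put $K_v:=F_v^+$ and $G:=\prod_{v|p}\GL_n(K_v)$. For $\rho:\Gal_F\to\GL_n(E)$ with absolutely irreducible reduction $\overline\rho$, let $\Pi(\rho)$ be the corresponding Hecke eigenspace of $p$-adic automorphic forms on $\mathbb G$. It is a Banach representation of $G$.

When $\rho$ is automorphic, a \emph{refinement} $\cF$ is a Jordan--H\"older filtration of the Weil--Deligne representation $\WD(\rho_v)$ for each $v|p$. It determines a parabolic subgroup $P$, irreducible locally analytic representations $C(w,\cF)$ indexed by a set $\sW^P$ of Weyl group elements, and an element $w_\cF\in\sW^P$ recording the position of $\cF$ relative to the Hodge filtration (see \S~\ref{notation}). The representation $C(1,\cF)$ is locally algebraic, and $w_\cF=1$ means that $\cF$ is non-critical. Our main result is the following.

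\begin{theorem}\label{A}
Suppose that $\rho$ satisfies the following conditions.
\begin{enumerate}
\item $\Pi(\rho)^{\lalg}\neq0$.
\item $p>2$, $\zeta_p\notin F$, and $\overline\rho(\Gal_{F(\zeta_p)})$ is adequate.
\item For each $v|p$, either $\rho_v$ is potentially crystalline, or the irreducible constituents of $\WD(\rho_v)$ are pairwise non-isomorphic.
\end{enumerate}
Then the irreducible Orlik--Strauch representations which embed in $\Pi(\rho)^{\an}$ are exactly the $C(w,\cF)$, where $\cF$ is a refinement and $w\le w_\cF$ in the Bruhat order.
\end{theorem}

Condition 1 says that $\rho$ is automorphic, and condition 2 is the usual Taylor--Wiles hypothesis. Breuil's conjecture (\cite[Conj.~5.3]{Br2}, see also \cite[Conj.~3.2.18]{BD}) concerns generic potentially crystalline $\rho_v$, which satisfy both alternatives of condition 3. So the theorem proves this conjecture under condition 2, and with it the conjecture \cite[Conj.~3.2.19]{BD} on companion points of Bernstein eigenvarieties.

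The first result of this type, for modular curves, is due to Breuil and Emerton \cite{BE}. Under condition 2, the generic crystalline case was proved by Breuil, Hellmann and Schraen \cite{BHS3}; see also \cite{Di1} for $n=2$ and \cite{Wu1}, \cite{Wu2} for non-regular weights. The first non-trianguline examples were found by Ding \cite[\S~5.6]{Di2}, for $K_v=\Q_p$ and $\rho_v$ with constituents of dimension at most $2$. For generic potentially crystalline $\rho_v$, Breuil and Ding \cite{BD} proved that the condition $w\le w_\cF$ is necessary, and that it is sufficient if no two blocks of $P$ of size $>1$ are adjacent. This left open, for example, the case where $n=4$ and $\WD(\rho_v)$ is a sum of two irreducible planes. In the Steinberg case, He \cite{He} proved the statement for $n=2$, and for $n>2$, $K_v\ne\Q_p$ under a hypothesis on the trianguline variety. The proofs in \cite{BHS3} and \cite{BD} rest on local models and on cycles on them. We replace these by the next theorem, which needs none of the conditions 1--3.

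Let $\lambda$ be a dominant integral weight and $\sigma$ an irreducible supercuspidal representation of the Levi subgroup of $P$. We denote by $I(w\cdot\lambda,\sigma)$ the associated Orlik--Strauch representation. When $\sigma$ comes from a refinement $\cF$ as in Breuil's conjecture, it is $C(w,\cF)$.

\begin{theorem}[see Theorem \ref{max}]\label{B}
Let $w$ be maximal among the elements of $\sW^P$ for which there is a non-zero map $I(w\cdot\lambda,\sigma)\to\Pi(\rho)^{\an}$. Then each $D_{\rig}(\rho_v)$ has a filtration whose graded pieces are de Rham, with Weil--Deligne representations prescribed by $\sigma$ and Hodge--Tate weights prescribed by $w\cdot\lambda$.
\end{theorem}

It follows, for instance, that the extremal constituent $C(w_\cF,\cF)$ in Breuil's conjecture appears for every $p$ and without adequacy (Corollary \ref{extremal}). We say nothing about multiplicities, or about constituents of the socle which are not of Orlik--Strauch type. When $\WD(\rho_v)$ has both monodromy and a repeated constituent, we obtain only Theorem \ref{B}.

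\medskip
Here is the idea of the proof. We move $\rho$ in a curve of $p$-adic eigenforms by adding $-ju$ to the weights of the $j$-th block. Near $u=0$ the family of Galois representations gives a free module of rank $n$, with a Hodge flag and a triangular endomorphism $\nu$, the Fontaine operator. For $u\ne0$ the eigenspaces of $\nu$ define a partial flag in position $w$. Theorem \ref{B} amounts to saying that this flag stays in its Schubert cell as $u\to0$. Up to constants, its coordinates in the cell are $g(\nu)/u^e$ for certain universal polynomials $g$, which vanish at semisimple points of certain root hyperplanes (\S~\ref{galois}).

The Fontaine operator is semisimple at classical points. By a density statement in a completed enveloping algebra, we deduce that $g(\nu)$ kills every vector which is killed by a two-sided ideal $J$ attached to those hyperplanes (\S~\ref{auto}). The classical points used here need not lie on the curve, or on any eigenvariety for $P$, and this is why the shape of $P$ plays no role. Maximality of $w$ forces $J$ to kill our family modulo $u^e$. Hence $u^e$ divides $g(\nu)$, as required (\S~\ref{families}). To deduce Theorem \ref{A}, we approximate $\rho$ in the patched deformation space by classical points whose refinement is in position exactly $w$, and pass to the limit (\S~\ref{patching}).

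Several ingredients have precedents. Bergdall \cite{Bg} obtained companion points on the eigencurve from the ramification of the weight map (see also \cite{BC}). That partial classicality forces a partial de Rham property was proved and used in finite slope by Ding \cite{Di1} and Wu \cite{Wu1}. Density of algebraic vectors is used in \cite{DPS} to compare the centre of the enveloping algebra with the Sen operator, and the Fontaine operator \cite{Fo} is central in Pan's work \cite{Pa}. The integral differential operators of \S~\ref{density} are modelled on \cite{AW}. The constructions of \S\S~\ref{slope}--\ref{filtrations} are one-parameter versions of those in \cite{Em}, \cite{HL}, \cite{KPX} and \cite{BD}. Specializing from generic points of a Schubert cell is an idea of \cite{BHS3}.

\subsection{Notation}\label{notation}

The coefficient field $E/\Q_p$ is finite, with ring of integers $\co$ and uniformizer $\varpi$. We enlarge it freely, and ``irreducible'' means absolutely irreducible. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$, uniformizers correspond to geometric Frobenius elements, and $\rec$ is the local Langlands correspondence of Harris--Taylor.

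Put $K:=\prod_{v|p}K_v$, so that $G=\GL_n(K)$, and let $\Sigma=\bigsqcup_v\Sigma_v$ be the set of embeddings of the $K_v$ in $E$. Galois-theoretic data and block decompositions are tuples indexed by $v$. We usually omit $v$, and statements about them are to be read at each $v$. Let $\fg:=\prod_{\tau\in\Sigma}\mathfrak{gl}_n(E)$, with its lattice $\fg_\co:=\prod_\tau\mathfrak{gl}_n(\co)$, and let $\sW:=S_n^\Sigma$. For a weight $\mu=(\mu_{\tau,i})$ put
\[h(\mu)_{\tau,i}:=\mu_{\tau,i}+1-i .\]
The dot action satisfies $h(w\cdot\mu)=wh(\mu)$, where $(wh)_{\tau,i}=h_{\tau,w_\tau^{-1}(i)}$. Let $L(\mu)$ be the simple $\fg$-module of highest weight $\mu$ for the upper triangular Borel subalgebra. We also write $L[\theta]$ for $L(\mu)$ when $\theta=h(\mu)$.

Let $P=L_PN_P$ be a standard parabolic subgroup of $G$, with opposite $\overline P$, modulus character $\delta_P$, Lie algebra $\fp\subseteq\fg$ and block sizes $n_1,\dots,n_k$. Put $d_j:=n_1+\dots+n_j$. Let $\sW^P$ be the set of minimal length representatives of $\sW_{L_P}\backslash\sW$. For an irreducible supercuspidal representation $\sigma=\otimes_j\sigma_j$ of $L_P$ and an integral $L_P$-dominant weight $\mu$, put
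\[r_j(\sigma):=\rec\big(\sigma_j\otimes|{\det}|^{(1-d_j-d_{j-1})/2}\big),\qquad I(\mu,\sigma):=\cF_{\overline P}^G(\overline L(-\mu),\sigma).\]
Here $\cF_{\overline P}^G$ is the Orlik--Strauch functor, and $\overline L(-\mu)$ is the simple module of highest weight $-\mu$ for the lower triangular Borel subalgebra.

Let $Q$ be the largest standard parabolic subgroup such that $\mu$ is $L_Q$-dominant. By \cite{OS} and \cite[\S~2]{Br1}, the functor $\cF_{\overline Q}^G(\overline L(-\mu),-)$ is exact and sends irreducible smooth representations of $L_Q$ to topologically irreducible representations of $G$. These are the \emph{irreducible Orlik--Strauch representations}. Moreover
\begin{equation}\label{PQ}
I(\mu,\sigma)\cong\cF_{\overline Q}^G\big(\overline L(-\mu),\Ind_{\overline P\cap L_Q}^{L_Q}\sigma\big),
\end{equation}
where $\Ind$ is unnormalized smooth induction.

Suppose that $(\rho_v)_v$ is de Rham of weights $h=h(\lambda)$ with $\lambda$ dominant integral, and let $\cF$ be a refinement. Define $P$ and $\sigma_\cF$ by requiring $r_j(\sigma_\cF)$ to be the $j$-th graded piece of $\cF$, the first being a subrepresentation. By \cite{Be}, refinements correspond to maximal filtrations of $D_{\rig}(\rho_v)$ by saturated $(\varphi,\Gamma)$-submodules. Let $w_\cF\in\sW^P$ be the element such that the $j$-th graded piece has $\tau$-weights $(w_\cF h)_{\tau,i}$, $d_{j-1}<i\le d_j$. (The element called $w_\cF$ in \cite{BD} is our $w_\cF w_0$.) Finally, for $w\in\sW^P$, let $C(w,\cF)$ be the constituent of $I(w\cdot\lambda,\sigma_\cF)$ which corresponds in (\ref{PQ}) to the unique generic constituent of the smooth induction.

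\section{The Fontaine operator in families}\label{galois}

In this section we construct some functions on a local Galois deformation space, and show that they lie in the ideal of a certain set of de Rham points. Fix a dominant integral weight $\lambda$ and an embedding $\tau\in\Sigma_v$. Put $h:=h(\lambda)$ and $h_i:=h_{\tau,i}$, so that $h_1>\dots>h_n$, and fix an integer $\ell>\max_i|h_i|$.

\subsection{Definition}\label{fontaine}

Let $A$ be an affinoid $E$-algebra and $D$ a $(\varphi,\Gamma)$-module over the Robba ring of $K_v$ with coefficients in $A$. Complete $D$ at a primitive $p^m$-th root of unity, with $m$ large, and take the component at an embedding $K_v(\mu_{p^m})\to E$ extending $\tau$. We obtain a finite projective $A[[t]]$-module $\Dd(D)$, on which the Lie algebra of $\Gamma$ acts by an $A$-linear derivation $\nabla$ with $\nabla t=t$. This construction commutes with base change and is unchanged when $m$ increases. The reduction of $\nabla$ modulo $t$ is the Sen operator at $\tau$. If $A$ is a field and $D$ is de Rham, then $\nabla$ is diagonalizable on $t^{-\ell}\Dd(D)/t^\ell\Dd(D)$.

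Suppose that $A$ is local artinian with residue field $E$. Let $W(D)$ be the generalized kernel of $\nabla$ on $\Dd(D)[1/t]$, and let $\nu:=\nabla|_{W(D)}$ be the \emph{Fontaine operator}. For large $i$, $\nabla$ is bijective on $t^i\Dd(D)$ and on $\Dd(D)[1/t]/t^{-i}\Dd(D)$. Hence $W(D)$ is a canonical direct summand, and is an exact functor of $\Dd(D)[1/t]$.

Suppose further that the $\tau$-Sen weights of $D/\fm_AD$ are $h_1,\dots,h_n$. Then $W(D)$ is the summand of $t^{-\ell}\Dd(D)/t^\ell\Dd(D)$ on which $\nabla$ is nilpotent. It has an $A$-basis $e_1,\dots,e_n$ such that
\[W^i:=W(D)\cap t^{-h_i}\Dd(D)=\langle e_i,\dots,e_n\rangle .\]
In this basis $\nu=(\nu_{ij})$ is lower triangular, and the Sen polynomial at $\tau$ is $\prod_i(X-h_i-\nu_{ii})$. By passing to the limit, we use the same notation over the completed local rings of an affinoid.

Over a field, the \emph{jump set} of a subspace $W'$ is $\{i\mid W'\cap W^i\ne W'\cap W^{i+1}\}$. If $A=E$ and $D'\subseteq D$ is saturated, the jump set of $W(D')$ is the set of $i$ such that $h_i$ is a $\tau$-Sen weight of $D'$.

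\subsection{Stable subspaces}

Fix $I\subseteq\{1,\dots,n\}$ and put
\[\Phi:=\{(a,b)\mid a\in I,\ b\notin I,\ a<b\},\qquad\delta(\nu):=\prod_{(a,b)\in\Phi}(\nu_{aa}-\nu_{bb}).\]
A subspace with jump set $I$ has a unique basis of the form $e_a+\sum_{b:(a,b)\in\Phi}c_{ba}e_b$, $a\in I$. We call the $c_{ba}$ its coordinates.

\begin{lemma}\label{linear}
There are polynomials $g_{ba}\in\Q[\nu_{ij}]$, for $(a,b)\in\Phi$, such that the following holds for every lower triangular matrix $\nu$ over a field of characteristic $0$.

(1) If $\delta(\nu)\ne0$, the only $\nu$-stable subspace with jump set $I$ has coordinates $g_{ba}(\nu)/\delta(\nu)$.

(2) Suppose that $\nu$ is diagonalizable, that $\nu_{a_0a_0}=\nu_{b_0b_0}$ for some $(a_0,b_0)\in\Phi$, and that no other two diagonal entries are equal. Then all the $g_{ba}(\nu)$ vanish.
\end{lemma}

\begin{proof}
The subspace with coordinates $c_{ba}$ is stable if and only if, for all $(a,b)\in\Phi$,
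\begin{equation}\label{ric}
(\nu_{aa}-\nu_{bb})c_{ba}=\nu_{ba}+\sum_{b'}\nu_{bb'}c_{b'a}-\sum_{a'}c_{ba'}\nu_{a'a}-\sum_{b'<a'}c_{ba'}\nu_{a'b'}c_{b'a},
\end{equation}
where $a'\in I$ and $b'\notin I$ lie strictly between $a$ and $b$. By induction on $b-a$ there is a unique solution whenever $\delta$ is invertible. Let $c_{ba}\in\Q[\nu_{ij}][1/\delta]$ be the universal solution, and put $g_{ba}:=\delta c_{ba}$.

Fix $(a_0,b_0)\in\Phi$. Put $\alpha:=\nu_{a_0a_0}-\nu_{b_0b_0}$, and let $A_0$ be the ring obtained from $\Q[\nu_{ij}]$ by inverting $\delta/\alpha$. By induction, $c_{ba}\in A_0$ if the interval $[a,b]$ does not contain $[a_0,b_0]$. So the right hand side $\gamma$ of (\ref{ric}) for $(a_0,b_0)$ lies in $A_0$. In the last sum of (\ref{ric}) the intervals $[a,b']$ and $[a',b]$ are disjoint, so one of $c_{ba'}$, $c_{b'a}$ lies in $A_0$. A second induction gives $c_{ba}\in A_0+A_0\gamma/\alpha$ for all $(a,b)$, that is,
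\begin{equation}\label{res}
g_{ba}\in\alpha A_0+\gamma A_0 .
\end{equation}
Thus $g_{ba}$ has no pole along any factor of $\delta$, and is a polynomial. This proves (1).

For $\nu$ as in (2), choose eigenvectors $e_i'\in e_i+\langle e_{i+1},\dots,e_n\rangle$. Those with $i\in I$ span a stable subspace with jump set $I$. Its coordinates for intervals shorter than $[a_0,b_0]$ are the values of the universal ones. Equation (\ref{ric}) for $(a_0,b_0)$ then gives $\gamma(\nu)=0$, and (2) follows from (\ref{res}).
\end{proof}

\subsection{An ideal of de Rham points}\label{dRideal}

Let $R^\square$ be the completed tensor product of the framed deformation rings of $n$-dimensional residual representations of the groups $\Gal_{K_v}$, and let $\fm$ be its maximal ideal. The generic fibre of $\Spf R^\square$ is the increasing union of the affinoids $\Spm R_s$, where $R_s:=R^\square[\fm^s/\varpi]^\wedge[1/p]$. Fix an $E$-point of $\Spm R_s$ with Sen weights $h$, and let $\widehat R$ be its completed local ring, which does not depend on $s$. Choosing a basis as in \S~\ref{fontaine}, we get a matrix $\nu$ over $\widehat R$, and elements $g_{ba}(\nu)\in\widehat R$.

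Let $\theta=(\theta_{\tau',i})_{\tau'\in\Sigma,\,1\le i\le n}$ be variables, and write $\theta_i:=\theta_{\tau,i}$. For $\beta=(a,b)\in\Phi$, let $Z_\beta$ be the hyperplane
\[\theta_a-\theta_b=h_a-h_b .\]
Choose $y_\beta\in\sW$ whose $\tau$-component sends $a$ to $1$ and $b$ to $2$. Let $\Theta_\beta$ be the set of integral $\theta\in Z_\beta$ such that
\[(y_\beta\theta)_{\tau',i}-(y_\beta\theta)_{\tau',i+1}>2\ell\quad\text{for all }(\tau',i)\ne(\tau,1).\]
For such $\theta$ the module $L[y_\beta\theta]$ is finite dimensional. Let $\fa_\beta\subseteq R_s[\theta]$ be the ideal of functions vanishing at all pairs $(z,\theta)$, where $\theta\in\Theta_\beta$ and $z\in\Spm R_s$ is de Rham of weights $y_\beta\theta$. Put $\fa:=\bigcap_\beta\fa_\beta$.

\begin{proposition}\label{ginideal}
The elements $g_{ba}(\nu)$ lie in the ideal generated by $\fa$ in $\widehat R[[\theta-h]]$.
\end{proposition}

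\begin{proof}
The ring $R_s[\theta]/\fa$ is reduced and excellent, so $\widehat R[[\theta-h]]/\fa$ is reduced. It suffices to show that $g_{ba}(\nu)$ vanishes modulo each of its minimal primes $\fq$. By flatness, $\fq$ lies over a minimal prime of $\fa_\beta$ for some $\beta=(a_0,b_0)$. At each of the points which define $\fa_\beta$, we have:
\begin{itemize}
\item[(i)] the Sen polynomial at $\tau$ is $\prod_i(X-\theta_i)$;
\item[(ii)] for $i<i'$, we have $\theta_i-h_i=\theta_{i'}-h_{i'}$ if and only if $(i,i')=(a_0,b_0)$;
\item[(iii)] the operator $\nabla-(\theta_{a_0}-h_{a_0})$ on $t^{-\ell}\Dd/t^\ell\Dd$ has corank at least $2$.
\end{itemize}
For (iii), note that $\nabla$ is diagonalizable with eigenvalues $\theta_i+i'$, where $-\ell\le i'<\ell$.

These properties persist over the residue field of $\fq$. Indeed (i), (iii) and the equality in (ii) are closed conditions, and a function vanishing at none of our points is not a zero divisor modulo $\fa_\beta$. Since the $h_i$ are distinct, (i) gives $\nu_{ii}=\theta_i-h_i$ modulo $\fq$. Since $\theta_{a_0}-h_{a_0}$ lies in the maximal ideal, the operator in (iii) is invertible on the complement of $W$. So the double eigenvalue $\nu_{a_0a_0}$ of $\nu$ has a $2$-dimensional eigenspace. The other eigenvalues are simple by (ii), and Lemma \ref{linear} (2) applies.
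\end{proof}

\section{$p$-adic automorphic representations}\label{auto}

In this section we show that the functions $g_{ba}(\nu)$ kill the $p$-adic automorphic forms which are killed by a certain ideal of the enveloping algebra.

\subsection{Global setup}\label{global}

We assume that $F/F^+$ is unramified and $\mathbb G$ is quasi-split at all finite places. Fix a place of $F$ above each $v|p$; it defines $\rho_v$ and an isomorphism $\mathbb G(F_v^+)\cong\GL_n(K_v)$. Fix a sufficiently small tame level $U^p$ which is hyperspecial at the inert places. Let $\widehat S(U^p,E)$ be the space of continuous functions $\mathbb G(F^+)\backslash\mathbb G(\mathbb A_{F^+}^\infty)/U^p\to E$. Let $\widehat S(U^p,E)_{\overline\rho}$ be its localization at an absolutely irreducible $\overline\rho$, and $\widetilde\bT_{\overline\rho}$ the completed Hecke algebra acting on it, normalized as in \cite[\S~3]{Di2}. The ring $\widetilde\bT_{\overline\rho}$ carries a lift of $\overline\rho$, so it is an $R^\square$-algebra. If $\rho$ is the specialization of this lift at a point, $\Pi(\rho)$ is the eigenspace at that point. We shall use only the following properties.

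\begin{definition}
Let $R$ be a complete noetherian local $R^\square$-algebra with finite residue field. Let $\Pi$ be a unitary Banach representation of $G$, with a commuting action of $R$ preserving the unit ball $\Pi^0$. For a closed point $x$ of $\Spec R[1/p]$, denote by $\Pi[x]$ the eigenspace and by $\rho_x$ the tuple of local Galois representations. We call $(R,\Pi)$ an \emph{arithmetic pair} if:
\begin{itemize}
\item[(A1)] $\sM:=\Hom_\co(\Pi^0,\co)$ is finite free over $\co[[H]]$ for some compact open subgroup $H\subset G$;
\item[(A2)] for every dominant integral $\mu$ and every compact open $H$, the ring $R^\square$ acts on $\Hom_H(L(\mu),\Pi)$ through a reduced $\co$-flat quotient whose $\overline\Q_p$-points are de Rham of weights $h(\mu)$;
\item[(A3)] if $L(\mu)\otimes\pi$ embeds in $\Pi[x]$, with $\mu$ dominant integral and $\pi$ smooth irreducible, then $\WD(\rho_x)$ and $\rec(\pi\otimes|{\det}|^{(1-n)/2})$ have the same semisimplification.
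\end{itemize}
\end{definition}

The pair $(\widetilde\bT_{\overline\rho},\widehat S(U^p,E)_{\overline\rho})$ is arithmetic. This follows from the description of its locally algebraic vectors by automorphic representations (see \cite[\S~3.1]{Di2}) and from local-global compatibility at $p$ \cite{Ca}.

Let $(R,\Pi)$ be arithmetic, let $H$ be a pro-$p$ group as in (A1), and put $\Lambda:=\co[[H]]$. We view $\sM$ as a right $\Lambda$-module. Since $\sM/\sM\fm_\Lambda$ is finite,
\begin{equation}\label{nilp}
\fm_R^s\sM\subseteq\sM\fm_\Lambda\quad\text{for large }s.
\end{equation}
In particular, the eigenvalues on $\Pi$ of elements of $\fm_R$ have absolute value $<1$.

\subsection{Density of finite dimensional representations}\label{density}

Keep the notation of \S~\ref{galois}, and fix $w\in\sW$ such that $w_\tau(a)<w_\tau(b)$ for all $(a,b)\in\Phi$. Define a two-sided ideal of $U(\fg)[\theta]$ by
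\[J:=\{X\mid X(\theta)\text{ kills }L[w\theta]\text{ for all }\beta\in\Phi\text{ and }\theta\in Z_\beta(E)\}.\]
For $m\ge0$, let $U_m:=U(p^m\fg_\co)[p^m\theta]$, let $\widehat U_m$ be its $p$-adic completion, and put $\cU_m:=\widehat U_m[1/p]$. For $X\in\cU_m$ and integral $\theta$, the element $X(\theta)$ acts on every algebraic representation.

\begin{proposition}\label{dense}
Let $X\in\cU_m$. If $X(\theta)$ kills $L[y_\beta\theta]$ for all $\beta\in\Phi$ and all $\theta\in\Theta_\beta$, then $X$ lies in the closure $\overline J$ of $J$.
\end{proposition}

\begin{proof}
Step (1): differential operators. Let $\mathbf G:=\prod_\Sigma\GL_n$ over $\co$. Let $\mathbf Q$ be the lower triangular parabolic subgroup whose Levi subgroup is $\GL_2\times\GL_1^{n-2}$ at $\tau$, and is the diagonal torus at the other embeddings. Let $\mathbf S:=\mathbf Q/[\mathbf Q,\mathbf Q]$, a torus, and consider the $\mathbf S$-torsor
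\[\mathbf G/[\mathbf Q,\mathbf Q]\longrightarrow\mathbf X:=\mathbf G/\mathbf Q .\]
Its $\mathbf S$-invariant vector fields form a vector bundle $\mathcal T$ on $\mathbf X$, which is a quotient of $\fg_\co\otimes\co_{\mathbf X}$. Let $\widetilde\cD$ be the sheaf of differential operators generated by $\co_{\mathbf X}$ and $\mathcal T$.

Fix $\beta=(a,b)$. Let $V_0:=\Sym^{h_a-h_b-1}(\co^2)$, viewed as a representation of $\mathbf Q$ through $\GL_2$, and let $\cV$ be the associated vector bundle on $\mathbf X$. There is an integral affine isomorphism $\theta\mapsto\psi$ from $Z_\beta$ to $\mathrm{Lie}(\mathbf S)^*$ such that, for $\theta\in\Theta_\beta$, the module $L[y_\beta\theta]$ is the space of sections over $E$ of the bundle attached to $V_0\otimes\psi$. Let $\cD:=\cV\otimes\widetilde\cD\otimes\cV^\vee$, with its filtration $F_i$ by order. Both $\fg_\co$ and the variables $\theta$ map to global sections of $F_1\cD$, the latter by way of the central subalgebra $\Sym\mathrm{Lie}(\mathbf S)$. Putting $\cD_m:=\sum_ip^{mi}F_i\cD$, we get a homomorphism
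\[U_m\longrightarrow\Gamma_\beta:=H^0(\mathbf X,\cD_m).\]
The graded sheaf of $\cD_m$ is isomorphic to $\mathcal End(\cV)\otimes\Sym\mathcal T$. It is coherent on $\mathbf X\times\Spec\Sym\fg_\co$, and $\mathbf X$ is projective, so its global sections are finitely generated over $\Sym\fg_\co$. Hence $\Gamma_\beta$ is a finitely generated module over the noetherian ring $U_m$.

Step (2): completion. On the big cell $\Spec\co[x]$ of $\mathbf X$, where $x$ is a tuple of coordinates, the sections of $\cD_m$ form the algebra
\[\mathcal A_\beta=\End(V_0)\otimes\co[x,p^m\partial_x,p^m\psi].\]
The cell is dense in the smooth special fibre and the graded pieces of $\cD_m$ are vector bundles, so $\mathcal A_\beta/\Gamma_\beta$ has no $p$-torsion. Let $J'$ be the kernel of $U(\fg)[\theta]\to\prod_\beta\mathcal A_\beta[1/p]$. By Step (1) the cokernel of $U_m\to\prod_\beta\Gamma_\beta$ is noetherian. So the cokernel of the injection
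\[U_m/(J'\cap U_m)\longrightarrow\prod_\beta\mathcal A_\beta\]
has bounded $p$-power torsion, and this map remains injective after $p$-adic completion. Therefore the kernel of $\cU_m\to\prod_\beta\widehat{\mathcal A}_\beta[1/p]$ is the closure of $J'$.

Step (3): $X$ lies in this kernel. Let $f\in E[x]\otimes V_0$, so that $Xf\in E\langle x,p^m\psi\rangle\otimes V_0$. Restriction to the big cell embeds $L[y_\beta\theta]$ in $E[x]\otimes V_0$. The image contains $f$ once all the differences in the definition of $\Theta_\beta$ are large enough, since increasing them allows poles of arbitrary order along the complement of the cell. Such $\theta$ are $p$-adically dense in $Z_\beta(\Z_p)$, and $Xf$ vanishes at each of them. So $Xf=0$. An operator $\sum_ia_i(x,\psi)\partial_x^i$ which kills all polynomials is zero, by induction on the multi-index $i$.

Step (4): $J'\subseteq J$. Fix $\beta=(a,b)$. For $y\in\sW$, let $Z(y)$ be the set of $\theta\in Z_\beta(E)$ such that $J'(\theta)$ kills $L[y\theta]$. A two-sided ideal kills $L(\mu)$ if and only if the Harish-Chandra projections of its elements of weight $0$ vanish at $\mu$. So $Z(y)$ is Zariski closed. As $Z(y_\beta)$ contains $\Theta_\beta$, it is all of $Z_\beta(E)$.

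We now use Duflo's lemma (see \cite[Kap.~5]{Ja}): if $\alpha$ is a simple root and $\langle\mu,\alpha^\vee\rangle\notin\Z$, then $\Ann L(\mu)=\Ann L(s_\alpha\cdot\mu)$. Take $\theta\in Z_\beta(E)$ such that $\theta_a$ and $\theta_b$ are its only two coordinates with integral difference. In both $y_\beta\theta$ and $w\theta$ the entry $\theta_a$ comes before $\theta_b$. So one passes from the first to the second by exchanging adjacent entries, without ever exchanging these two. Hence $\theta\in Z(w)$. Such $\theta$ are Zariski dense, so $Z(w)=Z_\beta(E)$.
\end{proof}

\subsection{Vectors killed by $J$}

Let $(R,\Pi)$ be an arithmetic pair, and $x$ an $E$-point of $\Spec R[1/p]$ such that $\rho_x$ has Sen weights $h$. We apply \S~\ref{dRideal} to $\rho_x$. The ring $\widehat R$ acts on every vector killed by a power of $\fm_x$.

\begin{proposition}\label{kill}
Let $B$ be a local artinian $E[\theta]$-algebra with residue field $E$, such that $\theta\equiv h$ modulo $\fm_B$. If $f\in\Pi^{\an}\otimes_EB$ is killed by $J$ and by a power of $\fm_x$, then $g_{ba}(\nu)f=0$ for all $(a,b)\in\Phi$.
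\end{proposition}

\begin{proof}
As $f$ is locally analytic, $U_mf$ is bounded for some $m$, and $X\mapsto Xf$ extends continuously to $\cU_m$. Choose a congruence subgroup $H$ as in (A1) such that $\log H\subseteq p^{m+2}\fg_\co$ and $f$ is $H$-analytic. Exponentiating $\log H$ in $\widehat U_m$ gives a homomorphism $\Lambda=\co[[H]]\to\widehat U_m$ which sends $\fm_\Lambda$ into $\varpi\widehat U_m$, and for which $X\mapsto Xf$ is $\Lambda$-linear.

Consider the finite free right $\cU_m$-module $\mathcal M:=\sM\otimes_\Lambda\cU_m$. By (\ref{nilp}), for large $s$ the action of $R^\square$ on $\mathcal M$ extends continuously to $R_s$. We may assume that $\rho_x\in\Spm R_s$. For $f'$ in the finite dimensional space $R^\square Bf$, define a continuous pairing with values in $B$ by
\[\langle y\otimes X,f'\rangle:=y(Xf'),\qquad y\in\sM,\ X\in\cU_m .\]
We have $\langle ry,f\rangle=\langle y,rf\rangle$ for $y\in\mathcal M$ and $r\in R^\square[\theta]$, hence by continuity for $r\in R_s[\theta]$. Also $\langle\mathcal M\overline J,f\rangle=0$.

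Let $r\in\fa$ and $\theta\in\Theta_\beta$. The space $\mathcal M\otimes_{\cU_m}L[y_\beta\theta]=\sM\otimes_\Lambda L[y_\beta\theta]$ is dual to $\Hom_H(L[y_\beta\theta],\Pi)$. By (A2) and excellence, $R_s$ acts on it through a reduced quotient whose points are de Rham of weights $y_\beta\theta$. So $r$ kills it. In other words, the entries of the matrix of $r$ in a basis of $\mathcal M$ satisfy the hypothesis of Proposition \ref{dense}. Hence $r\mathcal M\subseteq\mathcal M\overline J$, and $rf=0$. Thus $\fa$ kills $f$, and we conclude by Proposition \ref{ginideal}.
\end{proof}

\section{One-parameter families}\label{families}

In this section we prove Theorem \ref{B} for any arithmetic pair. Fix $P$ and an irreducible supercuspidal representation $\sigma$ of $L_P$.

\subsection{Finite slope parts}\label{slope}

Let $L^\circ$ be the subgroup of $L_P$ generated by its compact subgroups. The characters of the lattice $L_P/L^\circ$ are the unramified characters. The restriction $\sigma|_{L^\circ}$ is finitely generated, and is projective among smooth representations. Put $H_m:=1+p^{m_0+m}M_n(\co_K)$ for $m\ge0$, with Iwahori decomposition $H_m=\overline N_mL_mN_m$. We take $m_0$ so large that $\sigma^{L_0}$ generates $\sigma|_{L^\circ}$, and that $H_0$ is as in (A1).

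Let $\zeta\in L_P$ be the central element equal to $p^{k-j}$ on the $j$-th block. If $Y$ is a smooth representation of $P$ over a commutative $E$-algebra $A$, the monoid $\{l\in L_P\mid lN_0l^{-1}\subseteq N_0\}$ acts on $Y^{N_0}$ by
\[l\cdot y:=[N_0:lN_0l^{-1}]^{-1}\sum_{g\in N_0/lN_0l^{-1}}gly .\]
Write $U_\zeta$ for the action of $\zeta$. Let $Y^{\fs}\subseteq Y^{N_0}$ consist of the vectors killed by a polynomial in $U_\zeta$ with constant term in $A^\times$. Then $U_\zeta$ is invertible on $Y^{\fs}$, so the monoid action extends to a smooth action of $L_P$. Put
\[\cJ(Y):=\Hom_{L^\circ}(\sigma\delta_P,Y^{\fs}).\]
This is a left exact functor of $Y$, and $L_P/L^\circ$ acts on it. The eigenspace $\cJ(Y)[\eta]$ of a character $\eta$ is $\Hom_{L_P}(\sigma\eta\delta_P,Y^{\fs})$.

Let $\mu$ be integral and $L_P$-dominant, so that $P$ acts algebraically on $L(\mu)$. For an admissible unitary Banach representation $\Pi'$ of $G$, Breuil's adjunction formula \cite[Prop.~4.2]{Br2}, combined with \cite[Thm.~3.5.6]{Em}, reads
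\begin{equation}\label{adj}
\Hom_G\big(I(\mu,\sigma\eta),(\Pi')^{\an}\big)\cong\cJ\big(\Hom_\fg(L(\mu),(\Pi')^{\an})\big)[\eta].
\end{equation}
We say that $I(\mu,\sigma)$ \emph{occurs at $x$} if it has a non-zero map to $\Pi[x]^{\an}$.

Now let $A$ be a reduced affinoid algebra. Let $\Pi_A$ be a Banach $A$-module with commuting continuous $A$-linear actions of $G$ and $R$, such that $\Pi_A|_{H_0}\cong\mathcal C(H_0,A)^{\oplus r}$. Let $\chi:L_P\to A^\times$ be a locally analytic character, and let $V_A$ be the twist by $\chi$ of the irreducible algebraic representation of $L_P$ of highest weight $\mu$. For $B=A$ or a finite dimensional quotient of $A$, put $\Pi_B:=\Pi_A\otimes_AB$, $V_B:=V_A\otimes_AB$, and
\[M_B:=U(\fg)\otimes_{U(\fp)}V_B,\qquad Y_B:=\Hom_{\fp,B}(V_B,\Pi_B^{\an})=\Hom_{\fg,B}(M_B,\Pi_B^{\an}).\]
Here $\Pi_B^{\an}$ is the union of the spaces of $H_m$-analytic vectors. The group $P$ acts smoothly on $Y_B$.

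\begin{lemma}\label{family}
Fix a point of $\Spm A$ and $s\in\Q$. After replacing $\Spm A$ by an affinoid neighbourhood of the point, there is a finite projective $A$-module $\cS\subseteq\cJ(Y_A)$, stable under $R$ and $L_P/L^\circ$, with the following property. For each finite dimensional quotient $B$ of $A$, the module $\cS\otimes_AB$ maps isomorphically onto the part of $\cJ(Y_B)$ on which $U_\zeta$ has slopes $\le s$.
\end{lemma}

\begin{proof}
Let $X_m$ be the module of $L_0N_0$-equivariant maps from $V_A$ to the $H_m$-analytic vectors of $\Pi_A$. Take $m\ge n$ such that $V_A$ is $L_m$-analytic. By the Iwahori decomposition, $X_m$ is the module of functions $\overline N_0\to(V_A^\vee)^{\oplus r}$ which are analytic on the cosets of $\overline N_m$. So it is orthonormalizable, its formation commutes with base change, and $X_m\to X_{m+1}$ is compact.

We have $\zeta^{-1}H_m\zeta\subseteq\overline N_{m+1}L_mN_0$, factor by factor. So the values of an element of $X_{m+1}$ are analytic for $\zeta^{-1}H_m\zeta$. As $N_0$ normalizes $H_m$, it follows that $U_\zeta$ maps $X_{m+1}$ continuously into $X_m$. Hence $U_\zeta$ is compact on $X_m$, and $(Y_B^{\fs})^{L_0}\subseteq X_m\otimes_AB$.

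By Riesz theory (\cite{Co}, \cite{Bu}), after shrinking $\Spm A$, the part of $X_m$ of slope $\le s$ is a finite projective direct summand which commutes with base change. It is the kernel of a polynomial in $U_\zeta$ with unit constant term. Let $Y'_B$ be the kernel of this polynomial on $Y_B^{N_0}$. It is a smooth representation of $L_P$. We have shown that $(Y_A')^{L_0}$ is finite projective, and that $(Y_A')^{L_0}\otimes_AB=(Y'_B)^{L_0}$ is the part of $(Y_B^{\fs})^{L_0}$ of slope $\le s$. By the choice of $m_0$, the functor $\Hom_{L^\circ}(\sigma\delta_P,-)$ is a direct summand of finitely many copies of $(-)^{L_0}$. So $\cS:=\Hom_{L^\circ}(\sigma\delta_P,Y'_A)$ has the required properties.
\end{proof}

\subsection{Classical points}\label{curve}

Let $(R,\Pi)$ be an arithmetic pair, and suppose that $I(\mu,\sigma)$ occurs at an $E$-point $x$. Let $\Spm A$ be a small closed disc around $0$, with coordinate $u$. Put
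\[\Pi_A:=\Pi\widehat\otimes_EA,\qquad\chi_j:=\exp(-ju\log\varepsilon),\qquad\chi:=\otimes_j(\chi_j\circ\det).\]
The derivative of $\chi$ is $u\xi$, where $\xi_{\tau,i}:=-j$ for $d_{j-1}<i\le d_j$. Apply Lemma \ref{family} at $u=0$, with $s$ the valuation of the scalar $(\sigma\delta_P)(\zeta)$, keeping $\Spm A$ a disc. Let $\bT\subseteq\End_A(\cS)$ be the $A$-algebra generated by $R$ and $L_P/L^\circ$. It is finite and torsion free over $A$. By (\ref{adj}) it has a maximal ideal $\fn$ given by $u=0$, by $x$, and by the trivial character.

Let $C$ be the normalization of an irreducible component of $\Spm\bT$ through $\fn$, and let $z_0\in C$ lie over $\fn$. Enlarging $E$, we may assume that $z_0$ is rational. Then $C$ is a smooth connected affinoid curve, finite and surjective over the disc. It carries an unramified character $\eta=\otimes_j(\eta_j\circ\det)$. The map $R\to\co(C)$ is continuous, by the remark after (\ref{nilp}) and the maximum principle. So $C$ carries a family of Galois representations. Let $D$ be its $(\varphi,\Gamma)$-module.

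\begin{proposition}\label{classical}
Let $z\in C$ be such that $u=u(z)$ is a sufficiently large integer divisible by $2(p-1)$. Put $\mu_z:=\mu+u\xi$ and $\sigma_z:=\sigma\eta_z\otimes(\otimes_j|{\det}|^{-ju})$. Then $\rho_z$ is de Rham of weights $h(\mu_z)$, and $\WD(\rho_z)$ is the direct sum of the $r_j(\sigma_z)$, which are pairwise non-isomorphic. The refinement $\cF_z$ with $\sigma_{\cF_z}=\sigma_z$ satisfies $w_{\cF_z}=1$.
\end{proposition}

\begin{proof}
We write $O(1)$ for quantities bounded independently of $z$, such as the valuations of the values of a unit of $\co(C)$. The weight $\mu_z$ is dominant. There is an eigenvector for $z$ in the fibre of $\cS$. Let $\phi$ be one of its values. It is an $N_0$-invariant $\fg$-linear map from the parabolic Verma module of highest weight $\mu_z$ to $\Pi^{\an}$, and is an eigenvector of $U_\zeta$ of slope $O(1)$.

The kernel of the map from this Verma module to $L(\mu_z)$ is generated by singular vectors $m_\alpha$ of weight $s_\alpha\cdot\mu_z=\mu_z-(u+O(1))\alpha$, where $\alpha$ runs over the simple roots outside $L_P$. The vector $m_\alpha$ is fixed by $N_P$. Since $\alpha(\zeta)=p$ and $\chi$ is unitary, $\zeta$ acts on $m_\alpha$ by a scalar of valuation $-u+O(1)$. Hence $\sum_{g\in N_0/\zeta N_0\zeta^{-1}}g\zeta$ multiplies $\phi(m_\alpha)$ by a scalar of valuation $-u+O(1)$. This operator has norm $\le1$, so $\phi(m_\alpha)=0$ for large $u$.

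Now $\varepsilon(y)=|y|\prod_{\tau\in\Sigma_v}\tau(y)$ for $y\in K_v^\times$. So by (\ref{adj}), the representation $I(\mu_z,\sigma_z)=L(\mu_z)\otimes\Ind_{\overline P}^G\sigma_z$ occurs at $z$. By (A2) and (A3), $\rho_z$ is de Rham of weights $h(\mu_z)$, and the constituents of $\WD(\rho_z)$ are the $r_j(\sigma_z)$. We have
\[\val_p\big(\det r_j(\sigma_z)(p)\big)=jn_j[K_v:\Q_p]u+O(1).\]
So for large $u$ the $r_j(\sigma_z)$ are pairwise non-isomorphic, even after twisting one of them by $|\cdot|^{\pm1}$. Hence $\WD(\rho_z)$ is their direct sum.

Let $\kappa_\tau$ be the sum of the $\tau$-weights of the $j$-th step of the filtration of $D_z$ given by $\cF_z$. As $D_z$ is \'etale, this step has non-negative degree:
\[\sum_{\tau\in\Sigma_v}\Big(\kappa_\tau+u\sum_{i\le j}in_i\Big)+O(1)\ge0 .\]
The term for $\tau$ is $O(1)$ if the step has the $d_j$ largest $\tau$-weights, and is at most $-u+O(1)$ otherwise. For large $u$ only the first case can occur.
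\end{proof}

We call these points \emph{classical}. There are infinitely many, so they are Zariski dense in $C$. We deduce:

\begin{corollary}\label{sen}
The Sen weights of $D$ are $h(\mu)+u\xi$. In particular, those of $\rho_x$ are $h(\mu)$.
\end{corollary}

\subsection{Filtrations}\label{filtrations}

Let $\Delta_j^0$ be the de Rham $(\varphi,\Gamma)$-module with Weil--Deligne representation $r_j(\sigma)$ and with all its weights equal to $\min_{\tau,i}h(\mu)_{\tau,i}$ (\cite{Be}). It has no non-zero proper saturated submodule. Let $\Delta_j$ be its twist over $C$ by the character $\eta_j\chi_j$. At a classical point $z$, the $j$-th graded piece of $D_z$ has the same Weil--Deligne representation as $\Delta_{j,z}$, and weights at least as large. So it embeds in $\Delta_{j,z}$.

\begin{lemma}\label{subs}
There are $(\varphi,\Gamma)$-submodules $0=D_0\subset\dots\subset D_k=D$ of ranks $d_j$, and maps $f_j:D_j\to\Delta_j$ with kernel $D_{j-1}$ which are non-zero at $z_0$.
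\end{lemma}

\begin{proof}
We argue by descending induction, requiring also that $D_{j,z}$ be the $j$-th step of $\cF_z$ for almost all classical $z$. Suppose $D_j$ constructed. The cohomology of $D_j^\vee\otimes\Delta_j$ is computed by a complex of finite projective $\co(C)$-modules in degrees $0,1,2$, compatibly with base change \cite[\S~4.4]{KPX}. Its fibres have non-zero $H^0$ at infinitely many points. As $\co(C)$ is a Dedekind ring, $H^0=\Hom(D_j,\Delta_j)$ is a non-zero direct summand of the term of degree $0$. So we can choose $f_j$ which is non-zero at $z_0$, and it is then non-zero at almost all points. Wherever it is non-zero, its image has rank $n_j$.

The kernel $D_{j-1}$ of $f_j$ is a reflexive sheaf on the product of $C$ with an annulus, which is a smooth surface. So it is a vector bundle of rank $d_{j-1}$, and is a $(\varphi,\Gamma)$-module by \cite[Prop.~2.2.7]{KPX}. The cokernel of $f_j$ has $\co(C)$-torsion over only finitely many points of $C$: this is true on a closed subannulus by noetherianity, and then everywhere by applying $\varphi$. At all other points, $D_{j-1,z}=\Ker f_{j,z}$. If moreover $z$ is classical and $f_{j,z}\neq0$, this kernel is the $(j-1)$-th step of $\cF_z$, because the $r_i(\sigma_z)$ are pairwise non-isomorphic.
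\end{proof}

Let $D'_j\subseteq D_{z_0}=D_{\rig}(\rho_x)$ be the saturation of the image of $D_{j,z_0}$. Let $\widehat\co$ be the completed local ring of $C$ at $z_0$, a discrete valuation ring in which $u\neq0$. Suppose now that $\mu=w\cdot\lambda$ with $\lambda$ dominant integral, and fix $\tau$. By Corollary \ref{sen} and \S~\ref{fontaine}, the family $D$ gives a free $\widehat\co$-module $W$ of rank $n$ with an operator $\nu$.

\begin{proposition}\label{flag}
(1) $D'_j/D'_{j-1}$ is de Rham, with Weil--Deligne representation $r_j(\sigma)$.

(2) There is a $\nu$-stable filtration of $W$ by direct summands $W_j$ of rank $d_j$, such that $\nu=-ju$ on $W_j/W_{j-1}$, and such that $W_j$ reduces to $W(D'_j)$ at $z_0$.
\end{proposition}

\begin{proof}
Consider the exact sequence
\[0\to\Dd(D_{j-1})\to\Dd(D_j)\to\Dd(\Delta_j)\]
over $\widehat\co[[t]]$. Modulo the maximal ideal of $\widehat\co$, the last map is surjective after inverting $t$. By Nakayama's lemma it is surjective after localizing at the prime generated by that maximal ideal, and the sequence then splits. So for each artinian quotient $B$ of $\widehat\co$, the sequence
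\[0\to\Dd(D_{j-1,B})[1/t]\to\Dd(D_{j,B})[1/t]\to\Dd(\Delta_{j,B})[1/t]\to0\]
is exact.

Taking $B=E$, we see that $D'_j$ has rank $d_j$. A $(\varphi,\Gamma)$-submodule of full rank has a quotient killed by a power of $t$. So $f_j$ induces $(D'_j/D'_{j-1})[1/t]\cong\Delta_j^0[1/t]$, which gives (1). For any $B$, the module $W(\Delta_{j,B})$ is free of rank $n_j$, and $\nu$ acts on it by the weight $-ju$ of $\eta_j\chi_j$, as $\Delta_j^0$ is de Rham. By exactness of $W(-)$, part (2) holds with $W_j:=\varprojlim_BW(D_{j,B})$.
\end{proof}

\subsection{Maximal companion constituents}

\begin{theorem}\label{max}
Let $(R,\Pi)$ be an arithmetic pair, $x$ a closed point of $\Spec R[1/p]$, $\lambda$ a dominant integral weight, and $h:=h(\lambda)$. Let $w$ be a maximal element of
\[\{w'\in\sW^P\mid I(w'\cdot\lambda,\sigma)\text{ occurs at }x\}.\]
Then, after enlarging $E$, the module $D_{\rig}(\rho_x)$ has a filtration by saturated $(\varphi,\Gamma)$-submodules whose $j$-th graded piece is de Rham, with Weil--Deligne representation $r_j(\sigma)$ and $\tau$-weights $(wh)_{\tau,i}$, $d_{j-1}<i\le d_j$. In particular, if $\rho_x$ is de Rham, it has a refinement $\cF$ with $\sigma_\cF=\sigma$ and $w_\cF=w$.
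\end{theorem}

\begin{proof}
Apply the preceding constructions to $\mu:=w\cdot\lambda$. Fix $\tau$ and $j$, and put $I:=w_\tau^{-1}\{1,\dots,d_j\}$. By Proposition \ref{flag} (1), it remains to show that $W(D'_j)$ has jump set $I$. Let $\Phi$ be attached to $I$, and put $e:=|\Phi|$. For $(a,b)\in\Phi$ we have $w_\tau(a)\le d_j<w_\tau(b)$, so the ideal $J$ of \S~\ref{density} is defined.

Step (1): reduction to a divisibility. Use the basis of $W$ obtained from the one over $\widehat R$ by base change. By Corollary \ref{sen}, $\nu_{aa}=u\xi_{\tau,w_\tau(a)}$. This is one of $-u,\dots,-ju$ exactly when $a\in I$. Hence $\delta(\nu)\in E^\times u^e$, and $W_j[1/u]$ is a stable subspace with jump set $I$. By Lemma \ref{linear} (1), its coordinates are $g_{ba}(\nu)/\delta(\nu)$. It suffices to prove that
\begin{equation}\label{div}
g_{ba}(\nu)\in u^e\widehat\co\quad\text{for all }(a,b)\in\Phi .
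\end{equation}
Indeed, the vectors $e_a+\sum_bc_{ba}e_b$ then form a basis of the direct summand $W_j$, so its reduction $W(D'_j)$ has jump set $I$. We may assume that $e\geq1$.

Step (2): the action of $J$ on a Verma module. Let $B:=A/u^e$. Make it an $E[\theta]$-algebra by $\theta\mapsto h+u\,w^{-1}\xi$, so that $w\theta=h(\mu+u\xi)$ in $B$. The $U(\fg)\otimes B$-module $M_B$ is generated by a highest weight vector $m^+$ of weight $\mu+u\xi$, and its generalized weight space of weight $\mu$ is $Bm^+$.

Let $X\in J$ have weight $0$. It acts on the highest weight vector of $L[w\theta]$ by a polynomial in $\theta$, and on $m^+$ by the image of this polynomial in $B$. The polynomial vanishes on each $Z_\beta$, so it is divisible by
\[\prod_{(a,b)\in\Phi}(\theta_a-\theta_b-h_a+h_b).\]
This product maps to a multiple of $u^e$, so $Xm^+=0$. Since $J$ is two-sided, it is graded by weights and $JM_B=BJm^+$. So $\mu$ is not a generalized weight of $JM_B$. The $\fg$-module $M_B$ is a successive extension of parabolic Verma modules of highest weight $w\cdot\lambda$. Therefore $JM_B$ has finite length, with constituents $L(w'\cdot\lambda)$, where $w'\in\sW^P$ and $w'>w$.

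Step (3): use of maximality. Every $U(\fg)\otimes B$-submodule of $M_B$ is stable under $P$, since $P$ acts algebraically on $M_B\otimes\chi^{-1}$. For a subquotient $M'$ of $M_B$, let $\cJ_\fn(M')$ be the part of
\[\cJ\big(\Hom_{\fg,B}(M',\Pi^{\an}\otimes B)\big)\]
killed by powers of $\fm_x$ and of the augmentation ideal of $L_P/L^\circ$. This is a left exact contravariant functor. By (\ref{adj}) and the maximality of $w$, it vanishes on $L(w'\cdot\lambda)$ for $w'>w$. So $\cJ_\fn(JM_B)=0$, and
\[\cJ_\fn(M_B)=\cJ_\fn(M_B/JM_B).\]
The elements of this space take their values in vectors killed by $J$ and by a power of $\fm_x$. By Proposition \ref{kill}, they are killed by the $g_{ba}(\nu)$.

Let $\widehat\cS$ and $\widehat\bT$ be the completions at $\fn$. By Lemma \ref{family}, $\cJ_\fn(M_B)=\widehat\cS/u^e$. We have thus shown that $g_{ba}(\nu)\widehat\cS\subseteq u^e\widehat\cS$. Now $\widehat\cS$ is a faithful $\widehat\bT$-module which is finite free over $E[[u]]$. So $g_{ba}(\nu)/u^e\in\widehat\bT[1/u]$ is integral over $E[[u]]$, and its image in $\widehat\co[1/u]$ lies in $\widehat\co$. This proves (\ref{div}).
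\end{proof}

\section{Patching and the locally analytic socle}\label{patching}

We now prove Theorem \ref{A}. Throughout this section $\rho$ satisfies conditions 1 and 3. Let $L(\lambda)\otimes\pi$ be an irreducible locally algebraic subrepresentation of $\Pi(\rho)$. As $\rho$ is irreducible, the associated automorphic representation has cuspidal base change to $\GL_n$ over $F$. So $\pi$ is generic, and by \cite{Ca} each $\WD(\rho_v)$ is pure. In particular
\begin{equation}\label{gen}
\Hom\big(\WD(\rho_v),\WD(\rho_v)\otimes|\cdot|\big)=0 .
\end{equation}

\subsection{Refinements}

Consider the following condition on $\sigma$:
\begin{equation}\label{order}
r_j(\sigma)\not\cong r_i(\sigma)\otimes|\cdot|\quad\text{for all }i<j .
\end{equation}
It is preserved under unramified twists close to $1$. By \cite[Thm.~4.11]{BZ} and duality, it implies that for every $Q\supseteq P$, the representation $\Ind_{\overline P\cap L_Q}^{L_Q}\sigma$ has a unique irreducible quotient, which is generic.

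\begin{lemma}\label{reduce}
(1) For every refinement $\cF$, the representation $\sigma_\cF$ satisfies (\ref{order}).

(2) Every irreducible Orlik--Strauch subrepresentation of $\Pi(\rho)^{\an}$ is a $C(w,\cF)$ with $w\le w_\cF$.

(3) If $I(w\cdot\lambda,\sigma_\cF)$ occurs at $\rho$, then $C(w,\cF)$ embeds in $\Pi(\rho)^{\an}$.
\end{lemma}

\begin{proof}
(1) Write $r_i:=r_i(\sigma_\cF)$, and suppose that $r_j\cong r_i\otimes|\cdot|$ with $i<j$. We claim that $r_i$ is a subobject and $r_j$ is a quotient of $\WD(\rho_v)$, contradicting (\ref{gen}). There are no non-split extensions between non-isomorphic irreducible Weil representations, so the claim holds if the monodromy $N$ is zero. Otherwise, by condition 3, the Weil representation is the direct sum of the pairwise distinct $r_1,\dots,r_k$. The only component of $N$ which can start at $r_i$ or end at $r_j$ is $r_i\to r_j$. It vanishes because $N$ preserves $\cF$, and the claim follows.

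(2) Suppose that $\cF_{\overline Q}^G(\overline L(-\mu),\pi')$ embeds, with $Q$ maximal for $\mu$ and $\pi'$ irreducible. Write $\pi'$ as a quotient of $\Ind_{\overline P\cap L_Q}^{L_Q}\sigma$, with $P\subseteq Q$ and $\sigma$ supercuspidal. By (\ref{PQ}), $I(\mu,\sigma)$ occurs at $\rho$. By Corollary \ref{sen}, $\mu=w\cdot\lambda$ with $w\in\sW^P$. Theorem \ref{max}, applied to a maximal element above $w$, gives a refinement $\cF$ with $\sigma_\cF=\sigma$ and $w\le w_\cF$. By (1), $\pi'$ is generic.

(3) A non-zero image of $I(w\cdot\lambda,\sigma_\cF)$ contains $\cF_{\overline Q}^G(\overline L(-w\cdot\lambda),\pi')$ for some constituent $\pi'$ of the smooth induction in (\ref{PQ}). The proof of (2) shows that $\pi'$ is the generic one.
\end{proof}

\begin{corollary}\label{extremal}
Suppose that $\Pi(\rho)^{\lalg}\neq0$ and that each $\WD(\rho_v)$ has pairwise non-isomorphic constituents. Let $\cF$ be a refinement. Then $C(w_\cF,\cF)$ embeds in $\Pi(\rho)^{\an}$, and $C(w,\cF)$ does not embed unless $w\le w_\cF$.
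\end{corollary}

\begin{proof}
By Lemma \ref{reduce} (1), $\pi$ is a quotient of $\Ind_{\overline P}^G\sigma_\cF$. So the set of $w$ such that $I(w\cdot\lambda,\sigma_\cF)$ occurs at $\rho$ contains $1$. As $\cF$ is determined by $\sigma_\cF$, Theorem \ref{max} shows that $w_\cF$ is the only maximal element of this set. We conclude by Lemma \ref{reduce} (3), and by the fact that $C(w,\cF)$ is a quotient of $I(w\cdot\lambda,\sigma_\cF)$.
\end{proof}

\subsection{Patching}

From now on we assume condition 2 as well. The construction of \cite{CEGGPS}, in the form of \cite[Thm.~3.5]{BHS1}, gives a power series ring $S_\infty$ over $\co$, a complete noetherian local $S_\infty$-algebra $R_\infty=R^p_\infty\widehat\otimes R^\square$, and a unitary Banach representation $\Pi_\infty$ of $G$ with a commuting action of $R_\infty$. They have the following properties.
\begin{itemize}
\item[(P1)] The dual $\sM_\infty$ of the unit ball of $\Pi_\infty$ is finite projective over $S_\infty[[\GL_n(\co_K)]]$.
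\item[(P2)] There is a point $x=(x^p,(\rho_v)_v)$ of $\Spec R_\infty[1/p]$ with $\Pi_\infty[x]\cong\Pi(\rho)$.
\item[(P3)] $\Pi_\infty$ satisfies (A2) and (A3).
\item[(P4)] Let $\kappa$ be an irreducible smooth representation of $\GL_n(\co_K)$ which occurs in only one Bernstein component. Let $R^{\lambda,\kappa}$ be Kisin's potentially semistable quotient of $R^\square$, for the weights $h(\lambda)$ and the inertial type of that component. Then the dual of $\Hom_{\GL_n(\co_K)}(L(\lambda)\otimes\kappa,\Pi_\infty)$ is a finite $R_\infty[1/p]$-module, whose support is a union of irreducible components of $\Spec(R_\infty^p\widehat\otimes R^{\lambda,\kappa})[1/p]$.
\end{itemize}
For (P3) and (P4), see \cite[\S~4]{CEGGPS} in the potentially crystalline case and \cite{Py1} in general. These references patch at one place above $p$, so we recall the reasons, which do not depend on this.

Fix a weight and a level $H$ at $p$. Only finitely many inertial types occur at level $H$. Let $R'$ be the reduced $\co$-flat quotient of $R^\square$ for de Rham lifts of this weight and these types \cite{Ki}. For an element of the Weil group of $K_v$, its trace on $\WD(-)$ is given by an element of $R'[1/p]$. Its trace on $\rec(-\otimes|{\det}|^{(1-n)/2})$ is given by an element of the Bernstein centre, hence by a Hecke operator of level $H$. On classical forms of any Taylor--Wiles level, $R^\square$ acts through $R'$ and these two operators agree. After multiplication by a fixed power of $p$, these are identities between integral operators, so they survive patching. This gives (P3). Property (P4) holds because the module is projective over $S_\infty[1/p]$ by (P1), and $R_\infty^p\widehat\otimes R^{\lambda,\kappa}$ has the same dimension as $S_\infty$.

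By (P1) and (P3), $(R_\infty,\Pi_\infty[\fq])$ is an arithmetic pair for every $E$-point $\fq$ of $\Spec S_\infty[1/p]$. Below, convergence of $E$-points is for the $p$-adic topology.

\begin{lemma}\label{closed}
Let $x_i\to x$ be $E$-points of $\Spec R_\infty[1/p]$, and let $\eta_i\to1$ be $E$-valued unramified characters of $L_P$. If $I(\mu,\sigma\eta_i)$ occurs at $x_i$ for all $i$, then $I(\mu,\sigma)$ occurs at $x$.
\end{lemma}

\begin{proof}
Let $\fq_i\to\fq$ be the images of $x_i\to x$ in the generic fibre of $\Spf S_\infty$, and let $\Spm A$ be a small polydisc around $\fq$. Apply Lemma \ref{family} to $\Pi_A:=\Hom^{\mathrm{cts}}_{S_\infty}(\sM_\infty,A)$, with $\chi=1$ and with $s$ as in \S~\ref{curve}. The fibre of $\Pi_A$ at $\fq_i$ is $\Pi_\infty[\fq_i]$. We may assume that $\cS\cong A^d$, and we identify its fibres with $E^d$.

By (\ref{adj}), for large $i$ the fibre of $\cS$ at $\fq_i$ contains an eigenvector $\phi_i$ for $(x_i,\eta_i)$, of norm $1$, whose values factor through the quotient $L(\mu)$ of the Verma module. A subsequence converges to some $\phi\neq0$ in $E^d$. As an element of the fibre at $\fq$, it is an eigenvector for $(x,1)$. Factoring through $L(\mu)$ means lying in the kernels of the specializations of certain $A$-linear maps $\cS\to\Pi_A\cong\mathcal C(H_0,A)^{\oplus r}$. Evaluating at the points of $H_0$, this is a system of linear equations with coefficients in $A$. So it holds for $\phi$, and we conclude by (\ref{adj}).
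\end{proof}

\begin{lemma}\label{approx}
Let $\cF$ be a refinement of $\rho$, and let $w\le w_\cF$ in $\sW^P$. There are $E$-points $x_i\to x$ and unramified characters $\eta_i\to1$ such that:

(1) $\rho_{x_i}$ is de Rham of weights $h(\lambda)$, and $\WD(\rho_{x_i})$ has pairwise non-isomorphic constituents;

(2) $\rho_{x_i}$ has a refinement $\cF_i$ with $\sigma_{\cF_i}=\sigma_\cF\eta_i$ and $w_{\cF_i}=w$;

(3) $I(\lambda,\sigma_\cF\eta_i)$ occurs at $x_i$.
\end{lemma}

\begin{proof}
Step (1): filtered modules. Let $K'/K_v$ be a finite Galois extension over which $\rho_v$ is semistable. Then $\cF$ is a filtration of the associated $(\varphi,N,\Gal(K'/K_v))$-module. If its graded pieces are pairwise non-isomorphic, we leave this module unchanged. Otherwise $N=0$, by condition 3. In that case, choose a $\Gal(K'/K_v)$-stable splitting of $\cF$, and compose $\varphi$ with the operator which acts on the $j$-th summand by a scalar in $E^\times$ close to $1$. This preserves $\cF$, and twists its graded pieces by unramified characters close to $1$. For a general choice of scalars they become pairwise non-isomorphic.

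Next we move the Hodge filtration. For each $\tau$, the full flags in $D_{\mathrm{dR}}(\rho_v)_\tau$ in a given position relative to $\cF$ form a Schubert cell for the stabilizer of $\cF$. As $w_\tau\le w_{\cF,\tau}$, the Hodge flag lies in the closure of the cell of $w_\tau$, and it is a limit of $E$-points of that cell. We obtain a sequence of filtered $(\varphi,N,\Gal(K'/K_v))$-modules with the properties in (1) and (2), converging to that of $\rho_v$.

Step (2): Galois representations. By \cite{Py2}, there is an irreducible smooth representation $\kappa$ of $\GL_n(\co_K)$ such that an irreducible smooth representation of $G$ contains $\kappa$ if and only if it is generic and lies in the Bernstein component of $\pi$. Let $\mathcal X$ be the generic fibre of $\Spf R^{\lambda,\kappa}$. It carries a family of filtered modules \cite[Thm.~2.5.5]{Ki}. After adding the choice of a basis, the resulting map to the space of based filtered modules is smooth \cite[Prop.~3.3.1]{Ki}, hence open on $E$-points. So, discarding finitely many terms, the sequence of Step (1) comes from points $\rho_i\in\mathcal X(E)$ converging to $(\rho_v)_v$. Put $x_i:=(x^p,\rho_i)$.

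Step (3): locally algebraic vectors. The support in (P4) contains $x$, because $\pi$ is generic. By (\ref{gen}) and \cite[Thm.~D]{Al}, $(\rho_v)_v$ is a smooth point of $\mathcal X$, so it lies on a unique irreducible component $\mathcal X_0$. For $E$ large enough, the irreducible components in (P4) are products of components of the two factors. So the support contains $\{x^p\}\times\mathcal X_0$, and therefore contains $x_i$ for large $i$.

It follows that the admissible smooth representation $\pi_i:=\Hom_\fg(L(\lambda),\Pi_\infty[x_i]^{\an})$ contains $\kappa$. So it has a generic irreducible subquotient $\pi_i'$. An admissible representation decomposes according to supercuspidal support, so $\pi_i$ has an irreducible subrepresentation with the same support as $\pi_i'$. By (A3), this is the support of $\Ind_{\overline P}^G\sigma_{\cF_i}$. For large $i$, $\sigma_{\cF_i}$ satisfies (\ref{order}), so $\pi_i'$ is a quotient of this induction. By second adjointness and exactness of the Jacquet functor, $\sigma_{\cF_i}\delta_P$ is a subquotient of the admissible representation $(\pi_i)_{N_P}$. Being supercuspidal, it is also a subrepresentation. Second adjointness now gives a non-zero map $\Ind_{\overline P}^G\sigma_{\cF_i}\to\pi_i$, which is (3).
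\end{proof}

\subsection{Locally analytic socle}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{reduce} (2), no representation other than those in the statement embeds. Conversely, let $\cF$ be a refinement and $w\le w_\cF$, and take $x_i$, $\eta_i$ as in Lemma \ref{approx}. By part (3) of that lemma, the set
\[\{w'\in\sW^P\mid I(w'\cdot\lambda,\sigma_\cF\eta_i)\text{ occurs at }x_i\}\]
is not empty. Let $w'$ be a maximal element. Apply Theorem \ref{max} to the arithmetic pair $(R_\infty,\Pi_\infty[\fq_i])$, where $\fq_i$ is the point of $S_\infty$ under $x_i$. We obtain a refinement $\cF'$ of $\rho_{x_i}$ with $\sigma_{\cF'}=\sigma_\cF\eta_i$ and $w_{\cF'}=w'$. The constituents of $\WD(\rho_{x_i})$ are pairwise non-isomorphic, so $\cF'=\cF_i$ and $w'=w$.

Thus $I(w\cdot\lambda,\sigma_\cF\eta_i)$ occurs at $x_i$ for all $i$. By Lemma \ref{closed} and (P2), $I(w\cdot\lambda,\sigma_\cF)$ occurs at $\rho$. By Lemma \ref{reduce} (3), $C(w,\cF)$ embeds in $\Pi(\rho)^{\an}$.
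\end{proof}

\end{document}
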